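# Sketching for Dense MAX-CUT Lower Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

The maximum cut of an $n$-vertex graph can be estimated to within $\epsilon n^2$ in time $2^{O(1/\epsilon^2)}$. The known lower bounds have $1/\epsilon$ in the exponent instead of $1/\epsilon^2$. In this paper, we close this gap by applying a Gram-preserving sketch to a hard sparse instance. Under Gap-ETH, time $2^{\Omega(1/\epsilon^2)}$ is necessary, even when $n=O(1/\epsilon^2)$. Under ETH, the same holds up to a polylogarithmic factor in the exponent. With no complexity assumption, we show that the sum-of-squares hierarchy needs degree $\Omega(1/\epsilon^2)$, which is also tight. We extend the results to free games with $k$ answers, where the optimal exponent of the running time is $\log^2k/\epsilon^2$ and the optimal degree is $\log k/\epsilon^2$.

## 1 Introduction

Estimating
$$\mathrm{maxcut}(H)=\max_{\chi\in\{\pm1\}^n}\sum_{uv\in E(H)}\frac{1-\chi_u\chi_v}{2}$$
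to within $\epsilon n^2$ is the model problem of dense combinatorial optimization. Approximation schemes for it are based on exhaustive sampling [4], property testing [15], weak regularity [14] and linear programming hierarchies [30]. The fastest known dependence on the accuracy is $2^{O(1/\epsilon^2)}$ [22].

Lower bounds come from sparse instances. Take a hard bounded-degree graph on $N$ vertices and replace each vertex by a cloud. Only a $\Theta(1/N)$ fraction of the vertex pairs is then used, so the gap becomes $\epsilon=\Theta(1/N)$ and the lower bound is $2^{\Omega(1/\epsilon)}$. The same quadratic discrepancy appears for free games. There, Aaronson, Impagliazzo and Moshkovitz [1] proved an upper bound of $n^{O(\epsilon^{-2}\log n)}$ and an ETH lower bound of $n^{\tilde\Omega(\epsilon^{-1}\log n)}$.

Our starting point is an idea from Mor-Yosef and Avron's work on principal component regression [23]. They solve a problem governed by $AA^T$ on a right sketch $AG^T$, and they show that it is enough for $G$ to approximately preserve the Gram matrix. A sketch size proportional to the stable rank achieves this.

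Cut values are also governed by a Gram matrix, that of the incidence matrix. Its stable rank is $\Theta(N)$, so sketching does not shrink the instance. It does *spread* the instance: after normalization, all entries of the sketch are $O(1/\sqrt N)$. This lets us reach $\epsilon=\Theta(1/\sqrt N)$.

### 1.1 Contributions

We first give deterministic conditions on a sketch under which a Boolean bilinear problem built from it has nearly the same value as the sparse instance. We treat true solutions and sum-of-squares (SoS) pseudo-solutions. The second case needs a new argument, because each variable of the sketched problem can depend on $\Omega(N)$ original variables. These results are in Section 3.

In Section 4 we generate such sketches and turn them into simple unweighted graphs. In Section 5 we extend the construction to free games, for every alphabet size. Table 1 lists the consequences.

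| | Known upper bound | Earlier lower bound | This paper |
|---|---|---|---|
| MAX-CUT, time | $2^{O(1/\epsilon^2)}$ [22] | $2^{\Omega(1/\epsilon)}$ | $2^{\Omega(1/\epsilon^2)}$ |
| MAX-CUT, SoS degree | $O(1/\epsilon^2)$ [30] | $\Omega(1/\epsilon)$ | $\Omega(1/\epsilon^2)$ |
| Free games, time | $2^{O(\log^2k/\epsilon^2)}$ [1, 29] | see Section 1.2 | $2^{\Omega(\log^2k/\epsilon^2)}$ |
| Free games, SoS degree | $O(\log k/\epsilon^2)$ [9, 30] | see Section 1.2 | $\Omega(\log k/\epsilon^2)$ |

*Table 1: Bounds for additive error $\epsilon$, omitting polynomial factors in the input size. The time lower bounds assume Gap-ETH. The degree lower bounds are unconditional.*

### 1.2 Related Work

The amount of input that must be *read* is now much better understood. Bender and Krauthgamer [7] and Bei and Wu [6] determined the vertex sample complexity, improving on [3], and He [18] obtained tight non-adaptive query bounds. Such results do not bound from below the time needed to process the input.

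Ailon and Alon [2] used clouds and random fill-in edges to prove NP-hardness of fully dense problems. Our last step (Section 4.2) is of this kind. Birthday repetition [1, 21] gives running time and hierarchy lower bounds for dense problems that are linear in $1/\epsilon$. It preserves satisfiability, and on satisfiable instances a linear dependence is achievable [21]. Jain, Koehler and Risteski [20] proved that correlation rounding is tight, along with hardness results in which the error is scaled by a Frobenius norm. We need bounded entries, which is a stronger requirement on a hard instance.

We also recall a 2026 preprint of Golowich [16], which we were unable to consult. As we remember it, it proves lower bounds of $n^{(\log n/\epsilon^2)^{1-o(1)}}$ for approximate Nash equilibria and, when $\epsilon\ge2^{-o(\sqrt{\log n})}$, for free games. Priority for the quadratic dependence in that range belongs to that work, and its techniques may overlap with ours. That range excludes small alphabets, and in particular MAX-CUT. For free games, what we add is an exponent with no loss under Gap-ETH, the full range of $\epsilon$ and $k$, and an unconditional degree bound.

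Embedding $\ell_2$ into $\ell_1$ by random signs has been used to prove hardness of matrix norms [8, 10]. Deterministic partitions as a replacement for birthday repetition appear in [5]. Reductions within the SoS hierarchy were developed by Tulsiani [27]. They substitute local functions for variables, and our substitutions are not local.

## 2 Preliminaries

### 2.1 Notation and Basic Definitions

We write $\|\cdot\|$ for the Euclidean and spectral norms, $\operatorname{avg}$ for a uniform average, and $x_+=\max(x,0)$. The notation $\alpha=\beta\pm\gamma$ means $|\alpha-\beta|\le\gamma$. For a matrix $B$, let $\|B\|_{\infty\to1}=\max x^TBy$ over sign vectors $x,y$. Our reductions round real numbers to logarithmically many bits. The resulting errors are negligible compared with all gaps, and we ignore them.

We use three standard facts [28, Chapter 4], in which $C$ is an absolute constant.

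- **(R1)** A uniformly random $G\in\{\pm1\}^{M\times T}$ has $\|G\|\le C(\sqrt M+\sqrt T+t)$ with probability at least $1-2e^{-t^2}$.
- **(R2)** If $0<\eta<1$ and $M\ge CT/\eta^2$, then $\|G^TG/M-I\|\le\eta$ with probability at least $0.999$. This is a special case of the stable rank bound of [11].
- **(R3)** Consider a symmetric $n\times n$ matrix with zero diagonal and independent, centered entries in $[-2,2]$ above the diagonal. Its norm is at most $C\sqrt n$ with probability at least $0.99$.

### 2.2 Sparse Cut Problems

Call $A\in\{0,\pm1\}^{N\times m}$ *$\Delta$-sparse* if each column has zero or two non-zeros and each row has at most $\Delta$ non-zeros. Define
$$q(w)=\frac{\|A^Tw\|^2}{2\Delta N},\qquad \mathrm{val}(A)=\max_{w\in\{\pm1\}^N}q(w).$$
If $A$ is the oriented incidence matrix of a graph, then $\|A^Tw\|^2$ is four times the size of the cut $w$. The problem $\mathrm{GapCut}(\Delta,\delta)$ is to decide, given $A$ and $\kappa$, whether $\mathrm{val}(A)\ge\kappa$ or $\mathrm{val}(A)\le\kappa-\delta$.

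We use the randomized forms of two hypotheses. *ETH* states that 3SAT on $N$ variables has no $O(2^{cN})$-time algorithm, for some $c>0$. *Gap-ETH* [13, 21] states the same for distinguishing satisfiable formulas with $O(N)$ clauses from those in which every assignment violates a fixed fraction of the clauses.

The following is the standard consequence of the linear-size reductions of Papadimitriou and Yannakakis [24]. The ETH part also uses sparsification [19] and Dinur's quasilinear PCP [12].

**Theorem 1** ([12, 19, 24]). *Under Gap-ETH there are $\Delta,\delta,c>0$ such that $\mathrm{GapCut}(\Delta,\delta)$ has no randomized $O(2^{cN})$-time algorithm. Under ETH there are $\Delta,\delta,a>0$ such that it has no randomized $O(2^{N/\log^aN})$-time algorithm.*

From now on $\Delta$ and $\delta\le1$ are fixed, and $\eta=\delta/20$. Constants may depend on them.

### 2.3 Pseudo-expectations

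For even $d$, a *pseudo-expectation of degree $d$* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $d$ on $\{\pm1\}^N$. It must satisfy $\tilde{\mathbb E}1=1$, and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le d/2$. The degree-$d$ SoS value of a problem is the largest pseudo-expectation of its objective.

A non-negative function of at most $d/2$ variables is a square, so its pseudo-expectation is non-negative. Every monomial $w_S$ of degree at most $d$ has $|\tilde{\mathbb E}w_S|\le1$. We extend $\tilde{\mathbb E}$ to *all* functions on the cube by setting $\tilde{\mathbb E}w_S=0$ for $|S|>d$. Expanding in monomials gives
$$|\tilde{\mathbb E}F|\le2^N\|F\|_\infty.\tag{1}$$

The next theorem follows from results of Grigoriev [17] and Schoenebeck [25]. Appendix A derives the form we need.

**Theorem 2.** *There are $\Delta,\delta,c_0>0$ such that for every sufficiently large $N$ there are a $\Delta$-sparse $A$ with $N$ rows and a pseudo-expectation of degree at least $c_0N$ with $\tilde{\mathbb E}q\ge\mathrm{val}(A)+\delta$.*

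## 3 Cut Problems with a Sketched Matrix

In this section we assume that $A$ has exactly $2\Delta N$ columns, some possibly zero. They are split into groups $A_1,\dots,A_\Gamma$ of $T\le N$ columns each. We sketch every group from the right with the same matrix $G\in\{\pm1\}^{M\times T}$, where $M=C_0T$ for a constant $C_0$. Put
$$z_\gamma(w)=A_\gamma^Tw\in[-2,2]^T,\qquad s_{\gamma j}(w)=\frac{(w^TA_\gamma G^T)_j}{\sqrt T}.$$
Then $q(w)=\operatorname{avg}_\gamma\|z_\gamma\|^2/T\in[0,4]$.

Fix an integer constant $K\ge200/\sqrt\eta$ and let $h=1/\lceil\eta^{-1/2}\rceil$. Let $\Theta$ be the set of the $2K/h$ midpoints of the grid $\{-K,-K+h,\dots,K\}$. The index set $\mathcal I=[\Gamma]\times[M]\times\Theta$ has size $C_1N$ for a constant $C_1$.

For $\iota=(\gamma,j,\theta)$, put $u_\iota(w)=s_{\gamma j}(w)-\theta$. The *sketched problem* is to maximize
$$\Phi(w,y)=\operatorname{avg}_{\iota\in\mathcal I}\;y_\iota\,u_\iota(w),\qquad w\in\{\pm1\}^N,\ y\in\{\pm1\}^{\mathcal I}.$$
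We denote its maximum by $\Phi^\star$. The offsets $\theta$ are there to make a Boolean maximization over $y$ measure *squared* length.

**Definition 3.** $G$ is a *flat sketch* if both of the following hold.

- **(G1)** $\|G^TG/M-I\|\le\eta$.
- **(G2)** $\operatorname{avg}_j\big(|(Gz)_j|/\sqrt T-K\big)_+^2\le\eta$ for every $z\in[-2,2]^T$.

Condition (G1) gives $\|A_\gamma G^TGA_\gamma^T/M-A_\gamma A_\gamma^T\|\le\eta\|A_\gamma\|^2$. This is the approximate Gram property used in [23].

### 3.1 Optimization Perspective

**Theorem 4.** *If $G$ is a flat sketch, then every $w$ satisfies*
$$2K\max_y\Phi(w,y)-K^2=q(w)\pm6\eta.$$
*In particular, $2K\Phi^\star-K^2=\mathrm{val}(A)\pm6\eta$.*

The proof rests on an identity.

**Lemma 5.** *Let $\psi(s)=2K\operatorname{avg}_\theta|s-\theta|-K^2$. Then $\psi(s)=s^2-\operatorname{dist}(s,\mathrm{grid})^2$. Hence*
$$s^2-h^2/4-(|s|-K)_+^2\le\psi(s)\le s^2.$$

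*Proof.* We have $s^2-\operatorname{dist}(s,\mathrm{grid})^2=\max_t(2ts-t^2)$, where $t$ ranges over the grid. This function is piecewise linear. Its slope starts at $-2K$ and increases by $2h$ at each $\theta\in\Theta$. The same is true of $\psi(s)=h\sum_\theta|s-\theta|-K^2$. Both functions vanish at $0$, because $h\sum_\theta|\theta|=K^2$. ∎

*Proof of Theorem 4.* The best $y$ has $y_\iota=\operatorname{sign}u_\iota$. So the left side equals $\operatorname{avg}_{\gamma,j}\psi(s_{\gamma j})$. By Lemma 5 and (G2), this is $\operatorname{avg}_{\gamma,j}s_{\gamma j}^2\pm2\eta$. By (G1),
$$\operatorname{avg}_js_{\gamma j}^2=\frac{z_\gamma^T(G^TG/M)z_\gamma}{T}=\frac{\|z_\gamma\|^2}{T}\pm4\eta.$$
Averaging over $\gamma$ completes the proof. ∎

### 3.2 Sum-of-Squares Perspective

**Theorem 6.** *For every $c_0\in(0,1]$ there is $c>0$ such that the following holds for all sufficiently large $N$. Let $\tilde{\mathbb E}$ be a pseudo-expectation on $w$ of degree at least $c_0N$. Suppose that $G$ satisfies (G1) and*
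$$\operatorname{avg}_{\gamma,j}\tilde{\mathbb E}s_{\gamma j}^4\le4800.\tag{2}$$
*Then there is a pseudo-expectation $\tilde{\mathbb E}^\star$ on $(w,y)$ of degree at least $cN$ with*
$$2K\,\tilde{\mathbb E}^\star\Phi-K^2\ge\tilde{\mathbb E}q-8\eta.$$

We cannot substitute $y_\iota=\operatorname{sign}u_\iota(w)$, since this function has high degree. We use a smooth randomized sign instead.

Let $\eta'=\eta/(4K)$. Take a continuous $6K$-periodic function with values in $[-1,1]$ that equals $\max(-1,\min(1,u/\eta'))$ on $[-2K,2K]$. Its Fejér means converge uniformly and stay in $[-1,1]$. This gives a real trigonometric polynomial $\phi$ with
$$|\phi|\le1\ \text{ on }\mathbb R,\qquad u\phi(u)\ge|u|-\eta'\ \text{ for }|u|\le2K.\tag{3}$$

By the Fejér–Riesz theorem, there is a complex trigonometric polynomial $\phi^\circ$ with $\phi^2+|\phi^\circ|^2=1$. Write $\phi$ and $\phi^\circ$ as combinations of exponentials $e^{i\omega u}$. Let the constant $\Lambda\ge1$ bound all the frequencies $|\omega|$ and the $\ell_1$ norms of both coefficient sequences.

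Given $w$, let the $y_\iota$ be independent signs with means $\phi(u_\iota(w))$. Using the extension of $\tilde{\mathbb E}$ from Section 2.3, define
$$\tilde{\mathbb E}'f=\tilde{\mathbb E}\big[\mathbb E_{y|w}f(w,y)\big].$$
This functional is linear and $\tilde{\mathbb E}'1=1$. The next two lemmas show that it is almost positive and has the right objective value. In both, $r$ is an even integer with $c_0N/5\le r\le c_0N/4$. We write $|f|_1$ and $|f|_2$ for the norms of the vector of multilinear coefficients of $f$.

**Lemma 7.** *There is $c>0$ such that every $f(w,y)$ of degree at most $D=\lfloor cN\rfloor$ satisfies $\tilde{\mathbb E}'f^2\ge-2^{-N}|f|_2^2$.*

*Proof.* Take $c\le c_0/4$. Write $f=\sum_Jf_J(w)y_J$, where $|J|\le D$ and $\deg f_J\le D$. For $I\subseteq\mathcal I$ define
$$F_I(w)=\sum_{J\supseteq I}f_J(w)\prod_{\iota\in I}\phi^\circ(u_\iota)\prod_{\iota\in J\setminus I}\phi(u_\iota).$$
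Since $\phi^2+|\phi^\circ|^2=1$, for every $w$ we have
$$\sum_I|F_I|^2=\sum_{J,J'}f_Jf_{J'}\prod_{\iota\in J\triangle J'}\phi(u_\iota)=\mathbb E_{y|w}f^2.\tag{4}$$

We now approximate each $F_I$ by a polynomial of low degree. Each product in $F_I$ is a combination of functions $e^{iv(w)}$, where $v=\sum_{\iota\in J}\omega_\iota u_\iota$ and $|\omega_\iota|\le\Lambda$. The coefficients of this combination have $\ell_1$ norm at most $\Lambda^D\le\Lambda^N$.

By (G1), $\operatorname{avg}_js_{\gamma j}^2\le8$ for every $w$. Hence $\sum_\iota u_\iota^2\le C_2N$, where $C_2=2C_1(8+K^2)$. The Cauchy–Schwarz inequality gives
$$|v(w)|\le\Lambda\sqrt{D\cdot C_2N}\le\Lambda\sqrt{cC_2}\,N.$$

Replace $e^{iv}$ by its Taylor polynomial of degree $r-1$ in $v$. Since $v$ is affine in $w$, this has degree less than $r$ in $w$. For small $c$, the error anywhere on the cube is at most
$$\frac{|v|^r}{r!}\le\tau:=\left(\frac{5e\Lambda\sqrt{cC_2}}{c_0}\right)^{c_0N/5}.$$
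None of $\Lambda,C_1,C_2$ depends on $c$. We may therefore choose $c$ so small that
$$3\tau\Lambda^N\,2^{2(1+C_1)N}\le2^{-N}.\tag{5}$$

We obtain complex polynomials $P_I$ of degree at most $D+r\le c_0N/2$ with $|F_I-P_I|\le\tau\Lambda^N|f|_1$. Since $|F_I|\le|f|_1$ and $\tau\Lambda^N\le1$,
$$\big||F_I|^2-|P_I|^2\big|\le3\tau\Lambda^N|f|_1^2.$$
The function $|P_I|^2$ is a sum of two real squares, so $\tilde{\mathbb E}|P_I|^2\ge0$. Apply (1) and sum over the $2^{C_1N}$ sets $I$ in (4). This gives
$$\tilde{\mathbb E}'f^2\ge-3\tau\Lambda^N\,2^{(1+C_1)N}|f|_1^2.$$
Finally, $|f|_1^2\le2^{(1+C_1)N}|f|_2^2$, and the claim follows from (5). ∎

**Lemma 8.** *For all sufficiently large $N$, we have $2K\,\tilde{\mathbb E}'\Phi-K^2\ge\tilde{\mathbb E}q-7\eta$.*

*Proof.* The left side equals $\operatorname{avg}_{\gamma,j}\tilde{\mathbb E}F(s_{\gamma j})$, where
$$F(s)=2K\operatorname{avg}_\theta\,(s-\theta)\phi(s-\theta)-K^2.$$
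For $|s|\le K$, Eq. (3) and Lemma 5 give $F(s)\ge s^2-h^2/4-2K\eta'\ge s^2-\eta$. For $|s|>K$ we have
$$F(s)\ge-2K|s|-K^2\ge-3s^2\ge s^2-4s^4/K^2.$$
Thus the function
$$Q(s)=F(s)-s^2+\eta+4s^4/K^2$$
is non-negative on all of $\mathbb R$.

To transfer this inequality to $\tilde{\mathbb E}$, replace each $\phi(s-\theta)$ in $Q$ by its Taylor polynomial of degree $r-1$ at $s=0$. Call the resulting polynomial $Q_r$. Since $|\phi^{(r)}|\le\Lambda^{r+1}$,
$$|Q(s)-Q_r(s)|\le R(s):=4K^2(1+s^2)\Lambda^{r+1}s^r/r!\qquad(s\in\mathbb R).$$
So $Q_r+R$ is a non-negative univariate polynomial of degree at most $r+2$. It is therefore a sum of squares, and $\tilde{\mathbb E}(Q_r+R)(s_{\gamma j})\ge0$.

On the cube, $|s_{\gamma j}|\le2\sqrt T\le2\sqrt N$. Hence $|Q-(Q_r+R)|\le2R\le N^{-\Omega(N)}$ there. By (1), $\tilde{\mathbb E}Q(s_{\gamma j})\ge-\eta$ for large $N$.

By (G1), the form $z^T(G^TG/M-(1-\eta)I)z$ is a sum of squares. Also $\tilde{\mathbb E}q\le4$, because $q$ is an average of functions of two variables that are at most $4$. It follows that
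$$\operatorname{avg}_{\gamma,j}\tilde{\mathbb E}s_{\gamma j}^2\ge(1-\eta)\tilde{\mathbb E}q\ge\tilde{\mathbb E}q-4\eta.$$
By (2) and the choice of $K$, we have $4\operatorname{avg}_{\gamma,j}\tilde{\mathbb E}s_{\gamma j}^4/K^2\le\eta$. Substituting these bounds into the definition of $Q$ proves the lemma. ∎

*Proof of Theorem 6.* We use the standard device of mixing in the uniform distribution. Let $\mathbb E_0$ be the uniform expectation over $(w,y)$, and set
$$\tilde{\mathbb E}^\star=(1-2^{-N})\tilde{\mathbb E}'+2^{-N}\mathbb E_0.$$
Since $\mathbb E_0f^2=|f|_2^2$, Lemma 7 shows that $\tilde{\mathbb E}^\star$ is a pseudo-expectation of degree $2D\ge cN$. Since $\mathbb E_0\Phi=0$, the mixing lowers the bound of Lemma 8 by at most $2^{-N}(K^2+4)\le\eta$. ∎

**Discussion.** The approximate Gram property is used twice. In Theorem 4 it preserves the objective. In Lemma 7 it limits the total energy of the sketch, so that any $cN$ of the forms $u_\iota$ together produce a phase of only $O(\sqrt c\,N)$. This is why the degree drops by only a constant factor.

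## 4 Sketched Dense MAX-CUT

We now show that the conditions of Section 3 can be met, and we turn the sketched problem into a graph.

### 4.1 Generating the Sketch

**Lemma 9.** *There are integer constants $K\ge200/\sqrt\eta$ and $C_0$ with the following properties. For every $T\ge1$, a uniformly random $G\in\{\pm1\}^{C_0T\times T}$ is a flat sketch with probability at least $0.99$. For any fixed $\tilde{\mathbb E}$ of degree at least $8$, it satisfies (2) with probability at least $0.99$.*

*Proof.* For large $C_0$, (G1) follows from (R2).

Assume (G1) and let $s=Gz/\sqrt T$ with $z\in[-2,2]^T$. Then $\|s\|^2\le8M$. So the set $J=\{j:|s_j|>K\}$ has at most $\beta M$ elements, where $\beta=8/K^2$. Writing $G_J$ for the corresponding rows of $G$,
$$\sum_j(|s_j|-K)_+^2\le\sum_{j\in J}s_j^2\le4\|G_J\|^2.$$

There are at most $(e/\beta)^{\beta M}$ sets of at most $\beta M$ rows. Apply (R1) to each of them with $t^2=\beta M\ln(e/\beta)+10$. With probability at least $0.999$, they all satisfy
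$$\|G_J\|^2\le C'\big(\beta M\ln(e/\beta)+T+10\big)$$
for an absolute constant $C'$. Choosing $K$ and then $C_0$ large makes this at most $\eta M/4$. This proves (G2).

For the last claim, write $z=z_\gamma$. Then
$$\mathbb E_G\,s_{\gamma j}^4=\frac{3\sum_{e,f}z_e^2z_f^2-2\sum_ez_e^4}{T^2}.$$
Each $z_e^2z_f^2$ depends on at most four variables and lies in $[0,16]$. Hence $\mathbb E_G\tilde{\mathbb E}s_{\gamma j}^4\le48$. Since $\tilde{\mathbb E}s_{\gamma j}^4\ge0$, Markov's inequality gives (2). ∎

The next lemma produces the groups. MAX-CUT needs only $L=1$. The general case is used in Section 5.

**Lemma 10.** *Let $N=TL^2$, and split the rows of a $\Delta$-sparse $A$ into $TL$ blocks of $L$ rows. After adding or removing zero columns, the columns can be partitioned in polynomial time into $2\Delta L$ colors such that:*

1. *each color consists of $L$ groups of $T$ columns;*
2. *each block has non-zeros in at most one column of each color.*

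*Proof.* Discard the zero columns. Say that two columns conflict if they have non-zeros in a common block. A column meets at most two blocks, and a block meets at most $\Delta L$ columns. So each column has fewer than $2\Delta L$ conflicts, and greedy coloring succeeds.

Columns of one color meet disjoint sets of blocks, so a color contains at most $TL$ columns. Pad each color with zero columns to exactly $TL$, and split it into $L$ groups. ∎

### 4.2 From the Sketch to a Graph

**Theorem 11.** *There are constants $C,c>0$ and a randomized algorithm with the following guarantee. Given a $\Delta$-sparse $A$ with $N$ rows and any $n\ge CN$, it runs in time $\mathrm{poly}(n)$. It outputs a simple graph $H$ on $n$ vertices and numbers $a$ and $b\ge cn^2/\sqrt N$ such that, with probability at least $0.98$,*
$$\mathrm{maxcut}(H)=a+b\,\big(\mathrm{val}(A)\pm7\eta\big).$$

*Proof.* Apply Lemma 10 with $L=1$ and $T=N$, and draw $G$ as in Lemma 9. Each row of $A_\gamma$ has at most one non-zero, so the entries of $A_\gamma G^T$ lie in $\{0,\pm1\}$.

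We first absorb the offsets into a matrix $B\in[-1,1]^{2N\times\mathcal I}$. For $v\in[N]$ and $\iota=(\gamma,j,\theta)$, set
$$B_{v,\iota}=\frac{(A_\gamma G^T)_{vj}}K,\qquad B_{N+v,\iota}=-\frac{\theta}{K\sqrt N}.$$
Let $x=(w,w')$, and let $\rho\in[-1,1]$ be the mean of the entries of $w'$. Then
$$(B^Tx)_\iota=\frac{\sqrt N}{K}\big(s_{\gamma j}(w)-\rho\theta\big).$$
The norm $\|B^Tx\|_1$ is convex in $\rho$. It is also even in $\rho$, because $\Theta=-\Theta$. So it is largest at $\rho=1$, and
$$\|B\|_{\infty\to1}=\frac{C_1N^{3/2}}K\,\Phi^\star.\tag{6}$$

Next we build the graph. Let $t=\lfloor n/(2(2+C_1)N)\rfloor$. For each row and each column of $B$, create $2t$ vertices. Give half of them the sign $\sigma_u=1$ and the other half the sign $\sigma_u=-1$. This uses $n_1=2t(2+C_1)N\ge n/2$ vertices. The remaining vertices are isolated and play no role.

Define a symmetric $n_1\times n_1$ matrix $W$ as follows. If $u$ belongs to row $i$ and $v$ belongs to column $\iota$, set $W_{uv}=W_{vu}=\sigma_u\sigma_vB_{i\iota}$. All other entries are zero. Join each pair $u\ne v$ independently with probability $(1-W_{uv})/2$.

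Let $S_{uv}$ be $-1$ on edges, $1$ on non-edges and $0$ on the diagonal. Put $E=S-W$. By (R3), $\|E\|=O(\sqrt n)$ with probability at least $0.99$. Since $\mathbf1^TW\mathbf1=0$, every cut $\chi$ satisfies
$$8\,\mathrm{cut}(\chi)=\sum_{u\ne v}(1-S_{uv})(1-\chi_u\chi_v)=n_1^2-(\mathbf1^T\chi)^2+\chi^TW\chi+\chi^TE\chi-\mathbf1^TE\mathbf1.\tag{7}$$

Let $x_i$ be the average of $\sigma_u\chi_u$ over the vertices of row $i$, and define $y_\iota$ likewise for column $\iota$. Then
$$\chi^TW\chi=8t^2x^TBy\le8t^2\|B\|_{\infty\to1}.$$
Conversely, take optimal sign vectors $x,y$, and set $\chi_u=\sigma_ux_i$ on row $i$ and $\chi_u=\sigma_uy_\iota$ on column $\iota$. This attains equality and has $\mathbf1^T\chi=0$. Therefore
$$\mathrm{maxcut}(H)=n_1^2/8+t^2\|B\|_{\infty\to1}\pm O(n^{3/2}).$$

Put
$$b=\frac{t^2C_1N^{3/2}}{2K^2}=\Theta(n^2/\sqrt N),\qquad a=n_1^2/8+bK^2.$$
By (6), $\mathrm{maxcut}(H)=a+b(2K\Phi^\star-K^2)\pm O(n^{3/2})$. The last error is at most $\eta b$ when $n\ge CN$ for a large $C$. Theorem 4 completes the proof. ∎

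### 4.3 Running Time and Degree

**Theorem 12 (Running Time).** *Under Gap-ETH there are $c,C>0$ such that no randomized $O(2^{c/\epsilon^2})$-time algorithm estimates $\mathrm{maxcut}(H)$ to within $\epsilon n^2$, even on graphs with $n\le C/\epsilon^2$ vertices. Under ETH the same holds for time $O(2^{\epsilon^{-2}/\log^a(1/\epsilon)})$, for some constant $a$.*

*Proof.* Apply Theorem 11 to an instance of $\mathrm{GapCut}(\Delta,\delta)$, with $n=\Theta(N)$. The maximum cuts in the two cases are separated by at least $b(\delta-14\eta)=6\eta b$. An estimate with accuracy $\epsilon=2\eta b/n^2=\Theta(1/\sqrt N)$ therefore decides the instance. Since $N=\Theta(1/\epsilon^2)$, Theorem 1 gives both claims. ∎

**Theorem 13 (Degree).** *There are absolute constants $c,C,\epsilon_0>0$ with the following property. For all $\epsilon\le\epsilon_0$ and $n\ge C/\epsilon^2$, some simple graph $H$ on $n$ vertices has an SoS value of at least $\mathrm{maxcut}(H)+\epsilon n^2$ at some degree at least $c/\epsilon^2$.*

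*Proof.* Take $A$ and $\tilde{\mathbb E}$ from Theorem 2, with $N=\lfloor c'/\epsilon^2\rfloor$ for a small constant $c'$. Run the construction of Theorem 11. With positive probability, $G$ is flat, (2) holds and $\|E\|=O(\sqrt n)$. Fix such an outcome, and let $\tilde{\mathbb E}^\star$ be given by Theorem 6.

Set $x=(w,\mathbf1)$. Substitute $\chi_u=\sigma_ux_i$ on rows, $\chi_u=\sigma_uy_\iota$ on columns, and $\chi_u=1$ on isolated vertices. This substitution does not increase degrees, so it yields a pseudo-expectation on cuts of degree $\Omega(N)$.

Under the substitution, $\mathbf1^T\chi=0$ on the $n_1$ active vertices, and $\chi^TW\chi/8=2Kb\,\Phi(w,y)$. Moreover, $\|E\|n_1+\chi^TE\chi$ is a sum of squares on the cube. So (7) gives
$$\tilde{\mathbb E}^\star\mathrm{cut}\ge a+b\big(2K\tilde{\mathbb E}^\star\Phi-K^2-\eta\big)\ge a+b\big(\mathrm{val}(A)+\delta-9\eta\big).$$
By Theorem 11, this exceeds $\mathrm{maxcut}(H)$ by at least $4\eta b=\Omega(n^2/\sqrt N)$. That is at least $\epsilon n^2$ when $c'$ is small. ∎

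**Discussion.** Theorem 12 shows that exhaustive search on a sample of $\Theta(1/\epsilon^2)$ vertices is optimal, up to the constant in the exponent. Theorem 13 shows that semidefinite constraints do not improve on the $O(1/\epsilon^2)$ Sherali–Adams rounds of [30] by more than a constant factor. Both lower bounds apply to any class of dense constraint satisfaction problems that contains MAX-CUT.

## 5 Extension to Free Games

A *free game* has question sets $X$ and $Y$, an alphabet of $k$ answers, and a payoff $V\in[0,1]$ that depends on two questions and two answers. The questions are drawn uniformly and independently. Each of two players answers as a function of their own question. The value $\omega$ is the largest expected payoff. The SoS relaxation uses one indicator variable for each question–answer pair.

**Theorem 14.** *Let $T,L\ge1$ and $N=TL^2$. From a $\Delta$-sparse $A$ with $N$ rows one can construct, in randomized time $4^L\mathrm{poly}(N)$, a free game with $k=2^L$ answers and $\Theta(TL)$ questions per player. With probability at least $0.99$, its value is*
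$$\omega=\frac12+\frac{K^2+\mathrm{val}(A)\pm6\eta}{4K(K+2)\sqrt T}.$$

*Proof.* Apply Lemmas 9 and 10. The two players act as follows.

- The first player receives a block $x$ and answers with signs $(w_v)_{v\in x}$.
- The second player receives a color $p$, an index $j\in[M]$ and an offset $\theta\in\Theta$. It answers with signs $(y_{\gamma j\theta})_{\gamma\in p}$, one for each of the $L$ groups of that color.

Pairs of strategies correspond exactly to pairs $(w,y)$. Define
$$U=\sum_{\gamma\in p}y_{\gamma j\theta}\left(\sum_{v\in x}(A_\gamma G^T)_{vj}\,w_v-\frac\theta{L\sqrt T}\right),\qquad V=\frac12+\frac U{2(K+2)}.$$
The rows of block $x$ have at most two non-zeros in the columns of color $p$. Hence $|U|\le2+K$, and so $V\in[0,1]$.

Averaging $U$ over the $TL$ blocks gives
$$\frac1{L\sqrt T}\sum_{\gamma\in p}y_{\gamma j\theta}\big(s_{\gamma j}(w)-\theta\big).$$
Averaging this over $(p,j,\theta)$ gives $\Phi(w,y)/\sqrt T$. Theorem 4 completes the proof. ∎

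**Corollary 15.** *Consider estimating the value of a free game with $k=2^L$ answers to within $\epsilon$.*

1. *Under Gap-ETH, there is $c>0$ such that no randomized algorithm does so in time $O(2^{c\log^2k/\epsilon^2})$ on games with $O(\log k/\epsilon^2)$ questions. Under ETH, the same holds with the exponent divided by $\mathrm{polylog}(\log k/\epsilon)$.*
2. *Unconditionally, for every $L\ge1$ and every $\epsilon$ below an absolute constant, there is a game on which SoS of degree $\Omega(\log k/\epsilon^2)$ errs by at least $\epsilon$.*

*Proof.* For the first part, take a GapCut instance with $N$ rows. Choose any $1\le L\le\lceil\sqrt N\rceil$ and put $T=\lceil N/L^2\rceil$. Pad $A$ with zero rows so that it has $TL^2\le5N$ rows. This reduces the gap by a factor of at most $5$, and we use the reduced gap as $\delta$.

By Theorem 14, an estimate with accuracy $\epsilon=\Theta(1/\sqrt T)$ decides the instance. The reduction takes time $2^{O(\sqrt N)}$, and $N=\Theta(L^2/\epsilon^2)$. Now apply Theorem 1.

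For the second part, let $T=\lfloor c'/\epsilon^2\rfloor$ and take the instance of Theorem 2 with $N=TL^2$. Choose a flat $G$ that satisfies (2), and apply Theorem 6. Each indicator variable of the game is a polynomial of degree at most $L$ in $(w,y)$. Substitution therefore gives a pseudo-expectation for the game of degree $\Omega(N/L)=\Omega(TL)$. Its value exceeds $\omega$ by at least
$$\frac{\delta-14\eta}{4K(K+2)\sqrt T},$$
which is at least $\epsilon$ when $c'$ is small. ∎

**Discussion.** The parameter $L$ is free, so the time bound holds for every efficiently computable tradeoff between $k$ and small $\epsilon$.

Our games have size $n=|X||Y|k^2=\Theta(T^2L^24^L)$. If $\epsilon\ge n^{-\beta}$ for a constant $\beta<1/4$, then $L=\Theta(\log n)$. The Gap-ETH bound then reads $n^{\Omega(\epsilon^{-2}\log n)}$, which matches the algorithm of [1].

The threshold $1/4$ cannot be raised. Enumerating the strategies of the player with fewer questions solves every free game exactly in time $2^{O(\sqrt n)}$.

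## 6 Conclusions and Future Work

We used Gram-preserving sketches to transfer hardness from sparse to dense problems. This determines the SoS degree needed for dense MAX-CUT and free games up to constant factors. Under Gap-ETH, it also determines the exponents of their running times up to constant factors.

Our reductions are randomized, and we did not try to optimize the constants. Under ETH alone, the exponent loses the polylogarithmic overhead of the PCP theorem. It would be interesting to know whether dense linear layers can replace part of the PCP construction and remove this loss. Another question is whether the smoothing in Theorem 6 gives SoS lower bounds for other reductions that pass through dense linear maps.

## References

[1] S. Aaronson, R. Impagliazzo, D. Moshkovitz. AM with multiple Merlins. CCC 2014.

[2] N. Ailon, N. Alon. Hardness of fully dense problems. Information and Computation, 2007.

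[3] N. Alon, W. Fernandez de la Vega, R. Kannan, M. Karpinski. Random sampling and approximation of MAX-CSPs. JCSS, 2003.

[4] S. Arora, D. Karger, M. Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. JCSS, 1999.

[5] Y. Babichenko, C. Papadimitriou, A. Rubinstein. Can almost everybody be almost happy? ITCS 2016.

[6] X. Bei, W. Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468.

[7] I. Bender, R. Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205.

[8] V. Bhattiprolu, M. Ghosh, V. Guruswami, E. Lee, M. Tulsiani. Approximability of $p\to q$ matrix norms. SODA 2019.

[9] F. Brandão, A. Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.

[10] J. Briët, O. Regev, R. Saket. Tight hardness of the non-commutative Grothendieck problem. Theory of Computing, 2017.

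[11] M. Cohen, J. Nelson, D. Woodruff. Optimal approximate matrix product in terms of stable rank. ICALP 2016.

[12] I. Dinur. The PCP theorem by gap amplification. JACM, 2007.

[13] I. Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC, 2016.

[14] A. Frieze, R. Kannan. Quick approximation to matrices and applications. Combinatorica, 1999.

[15] O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. JACM, 1998.

[16] N. Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. Preprint, 2026 (cited from memory).

[17] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. TCS, 2001.

[18] S. He. Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682.

[19] R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? JCSS, 2001.

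[20] V. Jain, F. Koehler, A. Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding. STOC 2019.

[21] P. Manurangsi, P. Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. ICALP 2017.

[22] C. Mathieu, W. Schudy. Yet another algorithm for dense Max Cut: go greedy. SODA 2008.

[23] L. Mor-Yosef, H. Avron. Sketching for principal component regression. arXiv:1803.02661.

[24] C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. JCSS, 1991.

[25] G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.

[26] L. Trevisan, G. Sorkin, M. Sudan, D. Williamson. Gadgets, approximation, and linear programming. SICOMP, 2000.

[27] M. Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. STOC 2009.

[28] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

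[29] G. Yaroslavtsev. Going for speed: sublinear algorithms for dense $r$-CSPs. Preprint, 2014.

[30] Y. Yoshida, Y. Zhou. Approximation schemes via Sherali–Adams hierarchy for dense constraint satisfaction problems and assignment problems. ITCS 2014.

## Appendix A: A Sparse Instance with a Linear-Degree Gap

We prove Theorem 2 by a standard gadget reduction, in the style of [26, 27].

Let $N_0=\lfloor N/101\rfloor$. Draw $100N_0$ independent equations $w_aw_bw_cw_d=\beta$ on $N_0$ variables. Each equation has four distinct random variables and a random sign $\beta$. By [17, 25], with probability $1-o(1)$ there is a pseudo-expectation of degree $\Omega(N_0)$ such that $\tilde{\mathbb E}[\beta w_aw_bw_cw_d]=1$ for every equation.

By Hoeffding's inequality and a union bound, with probability $1-o(1)$ every assignment violates at least $40N_0$ equations.

Delete all equations that contain a variable occurring more than $40000$ times. A variable of a given equation occurs at most $401$ times in expectation. So each equation is deleted with probability at most $4\cdot401/40000<0.05$. With probability at least $1/2$, at most $10N_0$ equations are deleted.

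Fix an outcome with all these properties, and let $m_0$ be the number of remaining equations. Every assignment violates at least $30N_0$ of them.

For each remaining equation, put $(\ell_1,\ell_2,\ell_3,\ell_4)=(-\beta w_a,w_b,w_c,w_d)$ and introduce a new sign variable $t$. Add to $A$ one column for each of the six forms $\ell_i-\ell_j$, and two columns for each of the four forms $\ell_i-t$. These columns contribute
$$\sum_{i<j}(\ell_i-\ell_j)^2+2\sum_i(\ell_i-t)^2=36-\Big(\sum_i\ell_i+2t\Big)^2$$
to $\|A^Tw\|^2$.

The equation holds exactly when $\sum_i\ell_i=\pm2$. So the maximum of this contribution over $t$ is $34+2\beta w_aw_bw_cw_d$. This equals $36$ if the equation holds and $32$ otherwise.

After padding to $N$ rows, $A$ is $\Delta$-sparse with $\Delta=200000$, and
$$\max_w\|A^Tw\|^2\le36m_0-120N_0.$$

Now substitute for each $t$ its optimal value, which is a function of four variables, and set the padding variables to $1$. This divides the degree of the pseudo-expectation by at most four and gives $\tilde{\mathbb E}\|A^Tw\|^2=36m_0$. Hence
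$$\tilde{\mathbb E}q\ge\mathrm{val}(A)+\frac{60N_0}{\Delta N},$$
and the last term is bounded below by a positive constant. ∎
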